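\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\TV}{TV}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hp}{\hat p_n}
\newcommand{\hF}{\hat F_n}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\allowdisplaybreaks

\title{\textbf{Pointwise limit laws from continuously indexed score equations: $k$-monotone densities and deconvolution}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that we sample from a mixture and want to know the mixing distribution function at one point. Suppose that the $(k-1)$th derivative of the kernel jumps on the diagonal. The nonparametric maximum likelihood estimator (NPMLE) has long been expected to converge at rate $n^{-1/(2k+1)}$, with a limit law that depends on the model only through a scale factor. Two obstacles have stood in the way of a proof. The gaps between the atoms of the NPMLE could not be controlled for general $k$, and its characterization involves, for most kernels, observations far from the point of interest.

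The NPMLE, like a collaborative targeted estimator, solves continuously indexed score equations at indices selected by the data. Carrying these equations over to oracle indices yields an inequality that improves each time the scale is halved. We deduce a high-level theorem that gives the size of the gaps, uniform rates and pointwise limit laws for every $k$.

The theorem settles the gap problem of Balabdaoui and Wellner, and makes their limit theory for $k$-monotone densities unconditional. It gives the limit law of the NPMLE under Laplace and integer-shape gamma errors. Together with a separate argument for the distant observations, it proves the cube-root limit conjectured by Groeneboom and Wellner for decreasing error densities, when the only jump is at the origin and under regularity and moment conditions.
\end{abstract}

\section{Introduction}

We want to estimate a mixing distribution, or the mixture density, at a given point. The NPMLE \cite{KW} requires no tuning parameter. It is defined implicitly, however, as a discrete distribution whose atoms are placed by the data. How close to the point of interest do the atoms fall, and what is the limit law of the estimator there?

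\paragraph{Literature overview.}
The $k$-monotone densities are the scale mixtures of Beta$(1,k)$ densities. The pointwise limit law of the NPMLE is due to Prakasa Rao \cite{PR} for $k=1$, and to Groeneboom, Jongbloed and Wellner \cite{GJWa,GJWb} for $k=2$; see also \cite{BRW} for log-concave densities. For general $k$, consistency and minimax lower bounds are in \cite{BW10} and a global rate is in \cite{GaoW}. Balabdaoui and Wellner \cite{BW07} singled out the \emph{gap problem}, which is to show that the atoms near a point are $O_P(n^{-1/(2k+1)})$ apart. They derived the limit theory from a conjecture on Hermite spline interpolation. That conjecture was later shown to be false \cite{BFW}. A way around it is suggested in \cite{BFW}, but we know of no unconditional solution for general $k$.

In deconvolution with a decreasing error density, Groeneboom and Wellner \cite{GW} conjectured that the NPMLE has a cube-root Chernoff limit; see also \cite{G13,GJ18}. This is known for special kernels that make the NPMLE explicit, such as the exponential one \cite{J98}. It is also known for a different, isotonic inverse, estimator \cite{vEJZ}. The route proposed for the NPMLE goes through the regularity of solutions to integral equations \cite{G13}, and it has been completed in a related model for incubation times \cite{G24}. To our knowledge the conjecture has not been proved for a general class of error densities. For Laplace errors, global rates for the NPMLE are given in \cite{S18}.

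Our question is suggested by an analogy with an idea of Ju, Chambaz and van der Laan \cite{JCL}. They fluctuate an estimator along a continuously indexed family of directions, and select the index by minimizing the empirical risk. The resulting estimating function vanishes at the selected index and is stationary there. By differentiating in the index, they carry the estimating equation over to an unknown oracle index. They \emph{assume} that the two indices are close (their assumption A5). For mixtures, closeness is the gap problem itself, and we obtain it as a conclusion.

We borrow several tools. The pattern of a localized energy inequality followed by an iteration over scales comes from elliptic regularity theory \cite{Gia}. Proving a limit law by tightness and uniqueness follows \cite{GJWa,GJWb}. The likelihood inequality for convex models is taken from \cite{Pf,vdG}, and the use of scores that are constant between atoms from \cite{GG}.

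\paragraph{Setting the scene.}
Let $\{q_y\}$ be a family of densities indexed by $y$ in an interval, and set $p_F\equiv\int q_y\,dF(y)$. We observe independent $X_1,\dots,X_n$ drawn from the law $P_0$ with density $p_0\equiv p_{F_0}$. Their empirical measure is $P_n$, and $Pf$ means $\int f\,dP$. The NPMLE $\hF$ maximizes $P_n\log p_F$ over probability distributions $F$. In our examples there is a maximizer with finite support \cite{Lin,GW,BW10}. We take any measurable choice of one, and set $\hp\equiv p_{\hF}$.

Introduce the estimating function $S_n(y)\equiv1-P_n(q_y/\hp)$. Moving mass toward $y$ cannot increase the likelihood, and $\int S_n\,d\hF=0$. This gives the classical conditions \cite{Lin}
\begin{equation}\label{eq:kkt}
S_n\ge0\ \text{ everywhere},\qquad S_n=0\ \text{ at every atom of }\hF .
\end{equation}
The atoms of $\hF$ are the selected indices. As in \cite{JCL}, $S_n$ vanishes there, and so does its derivative when it exists. The oracle indices are those drawn from $F_0$. In all our examples, the point of interest $x_0$ satisfies the following condition.
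\begin{description}
\item[C0] $F_0$ has a positive continuous density $f_0$ on a neighborhood of $x_0$.
\end{description}

We write $D$ for the derivative in the sense of distributions, $\osc_I f$ for $\sup_If-\inf_If$, $\TV$ for total variation and $\rightsquigarrow$ for convergence in law. The symbol $\lesssim$ hides a deterministic constant that does not depend on $n$, and ``w.h.p.'' means with probability tending to one. Given an integer $k\ge1$, we set
\[
\theta\equiv1/(2k+1),\qquad\delta_n\equiv n^{-\theta},\qquad\bar\delta_n\equiv(\log n/n)^{\theta}.
\]

\paragraph{Organization of the article.}
Section~\ref{sec:high} states the high-level result. Section~\ref{sec:local} applies it to $k$-monotone densities and to Laplace and gamma errors. Section~\ref{sec:decr} applies it to decreasing error densities. Section~\ref{sec:disc} says what remains open. The appendix contains the proofs.

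\section{High-level presentation and result}\label{sec:high}

Fix $k\ge1$, a sign $\varsigma\in\{-1,1\}$, and a bounded open interval $J\ni x_0$ on which $p_0$ is Lipschitz and bounded away from zero. We write $f\in BV_k(J)$ if $D^kf$ is a finite signed measure on $J$. Then $f,\dots,f^{(k-2)}$ are taken continuous and $f^{(k-1)}$ has bounded variation.

In this section $\hp\ge0$ may be any estimator of $p_0$. Let $e_n\equiv\varsigma(\hp-p_0)$, and let the residual measure $\rho_n$ and the weight $w_n$ be either
\[
\rho_n\equiv dx-dP_n/\hp,\quad w_n\equiv1/\hp,\qquad\text{or}\qquad\rho_n\equiv\hp\,dx-dP_n,\quad w_n\equiv1 .
\]
The first choice, which requires $\hp>0$ at the observations, corresponds to maximum likelihood. The second corresponds to least squares. The following assumptions need only hold w.h.p.
\begin{description}
\item[A1] $e_n\in BV_k(J)$, $e_n^{(k-1)}$ is right-continuous and $\int_J|e_n|=o_P(1)$. Moreover,
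\[
D^ke_n=\mu_n-c_n\,dx\quad\text{on }J,
\]
where $\mu_n$ is a nonnegative measure and $\sup_J|c_n-c|=o_P(1)$ for a deterministic continuous function $c$ bounded away from zero and infinity.
\item[A2] There is $\Lambda_n\in BV_k(J)$, with $\Lambda_n^{(k-1)}$ left-continuous, such that $\Lambda_n\ge0$ and $\int_J\Lambda_n\,d\mu_n=0$.
\item[A3] On $J$, for a constant $C$ and a nonnegative random variable $\zeta_n=o_P(\delta_n^k)$,
\[
(-1)^kD^k\Lambda_n=\varsigma\rho_n+s_n\,dx,\qquad|s_n|\le C\sum_{j<k}|\Lambda_n^{(j)}|+\zeta_n .
\]
\end{description}

The limit is described by a version of the same relations on the real line. Given a continuous $B:\R\to\R$, we look for $V$, locally in $BV_k$ with $V^{(k-1)}$ right-continuous, and a continuous $L$ such that
\begin{equation}\label{eq:limit}
\begin{gathered}
\mu\equiv D^kV+dt\ge0,\qquad L\ge0,\qquad\int L\,d\mu=0,\qquad(-1)^kD^kL=V-DB,\\
\int_{-R}^R(V^2+L)\,dt=o(R^{2k+1})\quad\text{as }R\to\infty .
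\end{gathered}
\end{equation}
Up to signs and scaling, the first line describes the ``invelope'' of \cite{GJWa,BW07}, and $L$ is its distance to integrated Brownian motion with drift.

\begin{lemma}\label{lem:unique}
For every continuous $B$, problem \eqref{eq:limit} has at most one solution.
\end{lemma}

\begin{theorem}[Local asymptotics -- a high-level result]\label{thm}
Suppose that \textbf{A1} to \textbf{A3} are met, and let $B$ be a standard two-sided Brownian motion. Then \eqref{eq:limit} almost surely has a solution. The process $V$ is stationary, and none of $V(0),\dots,V^{(k-1)}(0)$ is almost surely constant. Moreover:
\begin{enumerate}
\item[(i)] For every $m\ge1$, the probability that both $(x_0-T\delta_n,x_0)$ and $(x_0,x_0+T\delta_n)$ contain at least $m$ support points of $\mu_n$ tends to one as $n\to\infty$ and then $T\to\infty$.
\item[(ii)] Jointly in $0\le j<k$,
\[
n^{(k-j)\theta}\,e_n^{(j)}(x_0)\rightsquigarrow\big(p_0(x_0)^{k-j}c(x_0)^{2j+1}\big)^{\theta}\,V^{(j)}(0).
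\]
\item[(iii)] For every compact $J'\subset J$ and $0\le j<k$, $\sup_{J'}|e_n^{(j)}|=O_P(\bar\delta_n^{\,k-j})$ and $\sup_{J'}\Lambda_n=O_P(\bar\delta_n^{\,2k})$.
\end{enumerate}
\end{theorem}

\paragraph{Commenting on the high-level assumptions.}
In \textbf{A1}, $\mu_n$ carries the selected indices and $c\,dx$ the oracle ones. Consistency is required, but no rate. Assumption \textbf{A2} restates \eqref{eq:kkt}, with $\Lambda_n$ equal to $S_n$ times a positive function. Assumption \textbf{A3} says that $k$ differentiations in the index recover the residual measure, up to lower-order terms and a contribution $\zeta_n$ from distant observations.

The proof rests on one identity. For a cutoff function $\phi$, \textbf{A1} and \textbf{A2} give
\[
\int\phi\Lambda_nc_n\,dx=-\int\phi\Lambda_n\,D^ke_n .
\]
The left side is the estimating function averaged over oracle indices. Because $\Lambda_n\ge0$, it is a local $L^1$-norm of $\Lambda_n$. After integration by parts, the main term on the right side is $-\int\phi w_ne_n^2$. The identity thus bounds $\Lambda_n$ and $e_n$ together, and it needs no information on the configuration of the atoms.

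\section{$k$-monotone densities, Laplace and gamma errors: presentation and analysis}\label{sec:local}

\subsection{Preliminary}

Let $k\ge2$. In the \emph{$k$-monotone model},
\[
q_y(x)\equiv k(y-x)_+^{k-1}/y^k,\qquad x,y>0 .
\]
Here $(-1)^kD^kp_F=k!\,x^{-k}dF$. So \textbf{C0} says that $p_0$ is $C^k$ near $x_0>0$ and $(-1)^kp_0^{(k)}(x_0)>0$, as assumed in \cite{BW07}. We also consider the least squares estimator (LSE). It minimizes $\frac12\int p_F^2-P_np_F$ over finite nonnegative measures $F$ with $p_F\in L^2$, and it exists by \cite{BW10}. We denote it too by $\hF$ and $\hp$.

In the \emph{exponential-sum model}, $q_y(x)\equiv g(x-y)$ for $x,y\in\R$, where $g$ is the density of $\lambda_1Z_1+\dots+\lambda_kZ_k$. The $Z_i$ are independent standard exponential variables and the $\lambda_i$ are known nonzero reals. Equal $\lambda_i$ give gamma errors. The choice $k=2$, $\lambda_1=-\lambda_2$ gives Laplace errors.

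We set $\lambda\equiv(-x_0)^k/k!$ in the first model and $\lambda\equiv\prod_i\lambda_i$ in the second. In both, $\varsigma$ is the sign of $\lambda$.

\subsection{Asymptotics}

\begin{corollary}[The gap problem and the limit law -- every $k$]\label{cor:local}
Suppose that \textbf{C0} is met. Consider the NPMLE in either model, or the LSE in the $k$-monotone model provided that $\int x^{-1/2}p_0(x)\,dx<\infty$. For every $m$, the $m$ nearest atoms of $\hF$ on each side of $x_0$ lie within $O_P(n^{-1/(2k+1)})$ of $x_0$. Conclusions (ii) and (iii) of Theorem~\ref{thm} hold on a neighborhood of $x_0$, with $c(x_0)=f_0(x_0)/|\lambda|$. Finally,
\begin{equation}\label{eq:F}
n^{1/(2k+1)}\big(\hF(x_0)-F_0(x_0)\big)\rightsquigarrow\big(\lambda^2p_0(x_0)f_0(x_0)^{2k-1}\big)^{1/(2k+1)}\,V^{(k-1)}(0).
\end{equation}
\end{corollary}

For the NPMLE, nothing is assumed about $F_0$ away from $x_0$. In the $k$-monotone model, the pointwise rates match the lower bounds of \cite{BW10}.

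\section{Decreasing error densities: presentation and analysis}\label{sec:decr}

\subsection{Preliminary}

Now $k=1$ and $q_y(x)\equiv g(x-y)$ for $y\ge0$, where $g$ is a known density on $[0,\infty)$. Set $a\equiv g(0)$ and agree that $0/0=0$. Consider the following assumptions.
\begin{description}
\item[C1] For $x\ge0$, $g(x)=\int_x^\infty\pi$, where $\pi\ge0$ is right-continuous, has bounded variation and vanishes on $(-\infty,0)$. For every $r>0$, $\sup_{x\ge0}\pi(x+r)/g(x)<\infty$.
\item[C2] $F_0$ is continuous. For some $\tau>2$, both $\int y^\tau dF_0(y)$ and $\int_0^\infty(1+x)^\tau(g+\pi^2/g)(x)\,dx$ are finite.
\end{description}
The conditions on $g$ are met by the half-normal and half-logistic densities and by finite mixtures of exponentials. They are also met by $\alpha(1+x)^{-\alpha-1}$ for $\alpha>2$ and by $(\alpha+1)(1-x)_+^\alpha$ for $\alpha>1$.

The derivative of $S_n$ now involves the observations far from $x_0$. Their contribution is essentially a linear functional of
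\[
z_n\equiv(\hp-p_0)/(\hp+p_0).
\]
The Cauchy--Schwarz inequality bounds it by $O_P(n^{-1/3})$, whereas \textbf{A3} asks for $o_P(n^{-1/3})$. The second part of the next lemma provides the improvement.

\begin{lemma}\label{lem:weak}
Suppose that \textbf{C1} and \textbf{C2} are met. Then
\begin{enumerate}
\item[(i)] $\int(\hp-p_0)^2/(\hp+p_0)=O_P(n^{-2/3})$;
\item[(ii)] $\sup_{\psi\in\Psi}|P_0(\psi z_n)|=o_P(n^{-1/3})$ for every totally bounded $\Psi\subset L^2(P_0)$.
\end{enumerate}
\end{lemma}

The proof of (ii) uses no integral equation for an influence function. It compares $\hp$ with a data-dependent oracle, obtained by adding the fast oscillations of $\hF-F_0$ to $F_0$.

\subsection{Asymptotics}

\begin{corollary}[The Groeneboom--Wellner limit -- one jump]\label{cor:GW}
Suppose that \textbf{C0}, \textbf{C1} and \textbf{C2} are met. Let $\mathbb{C}$ be the minimizer of $t\mapsto B(t)+t^2$, which has Chernoff's distribution. Then
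\[
n^{1/3}\big(\hF(x_0)-F_0(x_0)\big)\rightsquigarrow\Big(\frac{4f_0(x_0)\,p_0(x_0)}{g(0)^2}\Big)^{1/3}\mathbb{C}.
\]
\end{corollary}

\section{Discussion}\label{sec:disc}

We have derived the local behavior of the NPMLE from the comparison of its score equations at selected and oracle indices. For $k$-monotone densities, this solves the gap problem and gives the limit law for every $k\ge2$, under the local smoothness condition of \cite{BW07}.

For deconvolution with a decreasing error density, Corollary~\ref{cor:GW} does not cover the conjecture of \cite{GW} in its full generality. We impose moment conditions and bounded variation of $g'$. More importantly, the conjecture allows further jumps of $g$ away from the origin. Such jumps link the error at $x_0$ to the errors at translates of $x_0$, and we make no claim in that case. Singularities of fractional order and smooth kernels, such as the Gaussian one, are also outside the scope of Theorem~\ref{thm}.

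\appendix
\section{Proofs}

We fix a smooth $\phi:\R\to[0,1]$ that equals one on $[-1/2,1/2]$ and has support in $(-3/4,3/4)$. The following inequalities are used throughout.

\begin{lemma}\label{lem:elem}
Let $I$ be an open interval of length $\ell$, and $I'$ the closed concentric interval of length $3\ell/4$. Let $f\in BV_k(I)$, with $f^{(k-1)}$ left- or right-continuous, and let $0\le j<k$ and $C_0>0$. With constants that depend only on $k$:
\begin{enumerate}
\item[(a)] $\sup_I|f^{(j)}|\lesssim\ell^{-j-1}\int_I|f|+\ell^{k-1-j}\osc_If^{(k-1)}$.
\item[(b)] If $f$ has $k$ distinct zeros in $I$, then $\sup_I|f^{(j)}|\le\ell^{k-1-j}\osc_If^{(k-1)}$.
\item[(c)] If $D^kf\ge-C_0\,dx$, then $|D^kf|(I')\lesssim\ell^{-k}\int_I|f|+C_0\ell$ and $\sup_{I'}|f^{(j)}|\lesssim\ell^{-j-1}\int_I|f|+C_0\ell^{k-j}$.
\item[(d)] If $D^kf\le-C_0\,dx$, then $\int_I|f|\gtrsim C_0\ell^{k+1}$, hence $\int_If^2\gtrsim C_0^2\ell^{2k+1}$.
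\end{enumerate}
\end{lemma}

\begin{proof}
By scaling, take $\ell=1$. For (a), subtract a Taylor polynomial of degree $k-1$. The remainder and its first $k-1$ derivatives are bounded by $\osc_If^{(k-1)}$, and all norms on polynomials of degree less than $k$ are equivalent. For (b), Rolle's theorem gives a zero of each $f^{(j)}$ with $j\le k-2$, and $\inf f^{(k-1)}\le0\le\sup f^{(k-1)}$. It remains to integrate.

For (c) and (d), take a smooth $\varphi\ge0$ with support in $I$ and equal to one on $I'$. Then $\int\varphi\,(D^kf+C_0dx)=(-1)^k\int f\varphi^{(k)}+C_0\int\varphi$. In case (c) this bounds the mass of $I'$ under the nonnegative measure $D^kf+C_0dx$, and the argument for (a) gives the second bound. In case (d) the left side is nonpositive.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:unique}}

Let $(V_1,L_1)$ and $(V_2,L_2)$ be solutions, with measures $\mu_1$ and $\mu_2$. Set $\Delta\equiv L_1-L_2$, so that $\Delta^{(k)}=(-1)^k(V_1-V_2)$. Set $Q(R)\equiv\int_{-R}^R(\Delta^{(k)})^2$, which is $o(R^{2k+1})$. With $\phi_R\equiv\phi(\cdot/R)$, integration by parts gives
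\begin{equation}\label{eq:mono}
\int\Delta^{(k)}(\phi_R\Delta)^{(k)}=\int\phi_R\Delta\,d(\mu_1-\mu_2)=-\int\phi_RL_2\,d\mu_1-\int\phi_RL_1\,d\mu_2\le0 .
\end{equation}

Fix an integer $N\ge2$. By Lemma~\ref{lem:elem}(d) and the growth condition, for all large $R$ every open subinterval of $[-R,R]$ of length $2R/(kN)$ is charged by both $\mu_1$ and $\mu_2$. Now $\Delta\le0$ on the support of $\mu_1$ and $\Delta\ge0$ on that of $\mu_2$. So each such interval contains a zero of $\Delta$. Apply Lemma~\ref{lem:elem}(b) on $N$ consecutive intervals of length $2R/N$. This yields
\[
\|\Delta^{(j)}\|_{L^2[-R,R]}\le(2R/N)^{k-j}Q(R)^{1/2},\qquad j<k .
\]
Since $|\phi_R^{(k-j)}|\lesssim R^{j-k}$, Leibniz's rule in \eqref{eq:mono} gives $Q(R/2)\le CN^{-1}Q(R)$, where $C$ depends only on $k$.

Choose $N\ge2^{2k+1}C$. Then $Q(2^i)/2^{i(2k+1)}$ is eventually nondecreasing in $i$. It tends to zero, so $Q=0$ and $V_1=V_2$. Finally, $\Delta$ is a polynomial of degree less than $k$ with at least $k$ zeros, so $L_1=L_2$. \qed

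\subsection{Proof of Theorem~\ref{thm}}

\emph{Step one: the macroscopic scale.}
The statements of this step hold on every compact subinterval of $J$. By \textbf{A1} and Lemma~\ref{lem:elem}(c) with $\ell$ arbitrarily small, $\sup|e_n|=o_P(1)$. By the same lemma with a fixed $\ell$, the variation of $e_n$ is w.h.p.\ bounded by a constant. So, w.h.p., $c_n$ and $w_n$ lie between two positive constants and the variation of $w_n$ is bounded by a constant. We work on this event.

Let $U_n(x)\equiv(P_n-P_0)(-\infty,x]$, and let $N_n$ be a right-continuous primitive of $\varsigma w_n\,dU_n$. Integration by parts gives $\osc_IN_n\lesssim\osc_IU_n$ for all intervals $I$. Assumption \textbf{A3} reads
\begin{equation}\label{eq:ode}
(-1)^kD^k\Lambda_n=(w_ne_n+s_n)\,dx-dN_n .
\end{equation}
By Lemma~\ref{lem:elem}(d), any fixed open interval is w.h.p.\ charged by $\mu_n$. It then contains a zero of $\Lambda_n$, by \textbf{A2}. Hence any fixed open interval $I$ w.h.p.\ contains $k$ zeros. Writing $M\equiv\sum_{j<k}\sup_I|\Lambda_n^{(j)}|$, Lemma~\ref{lem:elem}(b) and \eqref{eq:ode} give $M\lesssim o_P(1)+|I|M$. For short $I$ the last term is absorbed. By a finite covering, $\sup\Lambda_n=o_P(1)$.

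\medskip\emph{Step two: from one scale to the next.}
We may assume that $J'$ is an interval containing $x_0$. Choose $R_0\in(0,1]$ with $J'+[-R_0,R_0]\subset J$. For $x\in J'$ and $0<R\le R_0$, define
\[
\eta(x,R)\equiv R^{-2k-1}\int_{x-R}^{x+R}(e_n^2+\Lambda_n),\qquad
\beta(x,R)\equiv R^{-k-1}\osc_{[x-R,x+R]}U_n+R^{-k}\zeta_n .
\]
We claim that there is a constant $C_1\ge1$ such that, whenever $\eta\equiv\eta(x,R)\le1$ and $\beta\equiv\beta(x,R)\le1$,
\begin{equation}\label{eq:decay}
\eta(x,R/2)\le C_1\big(\eta^{1+\theta}+\beta\big)
\end{equation}
and, for $j<k$ and $I_R\equiv[x-R/2,x+R/2]$,
\begin{equation}\label{eq:sup}
\sup_{I_R}|e_n^{(j)}|\le C_1R^{k-j},\qquad\sup_{I_R}|\Lambda_n^{(j)}|\le C_1R^{2k-j},\qquad|D^ke_n|(I_R)\le C_1R .
\end{equation}

For $|t|<1$, set
\[
v(t)\equiv\frac{e_n(x+Rt)}{R^k},\qquad l(t)\equiv\frac{\Lambda_n(x+Rt)}{R^{2k}},\qquad W(t)\equiv\frac{N_n(x+Rt)-N_n(x)}{R^{k+1}} .
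\]
Then $\eta=\int_{-1}^1(v^2+l)$ and $|W|\lesssim\beta$. With tildes denoting the rescaled versions of $\mu_n,c_n,w_n,s_n$,
\[
D^kv=\tilde\mu-\tilde c\,dt,\qquad(-1)^kD^kl=(\tilde wv+\tilde s)\,dt-dW,\qquad|\tilde s|\lesssim\sum_{j<k}|l^{(j)}|+\beta .
\]
Here $\tilde c$ and $\tilde w$ lie between two positive constants, and $\int l\,d\tilde\mu=0$. Lemma~\ref{lem:elem}(c) gives the first and third bounds in \eqref{eq:sup}. It also gives $\TV(\phi v)\lesssim1$.

For an open $I\subset(-1,1)$ of length $\ell\le1$, let $M_I\equiv\sum_{j<k}\sup_I|l^{(j)}|$. Since $l\ge0$, Lemma~\ref{lem:elem}(a) yields
\[
M_I\lesssim\ell^{-k}\int_Il+\ell^{1/2}\|v\|_{L^2(I)}+\beta+\ell M_I .
\]
The last term is absorbed when $\ell\le\ell_0$, a constant. Taking $\ell=\ell_0$ proves the second bound in \eqref{eq:sup}. If $\eta=0$, then \eqref{eq:decay} is trivial. Otherwise, cut $(-1,1)$ into intervals of a common length $\ell\le\ell_0$ with $\ell\asymp\eta^\theta$. Summing $\ell M_I^2$ over them gives
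\begin{equation}\label{eq:interp}
\sum_{j<k}\|l^{(j)}\|_{L^2(-1,1)}\lesssim\ell^{1/2-k}\eta+\ell\eta^{1/2}+\beta\lesssim\eta^{1/2+\theta}+\beta .
\end{equation}

We now pass from the selected indices to the oracle ones. Since $\int\phi l\,d\tilde\mu=0$,
\[
\int\phi l\tilde c\,dt=-\int\phi l\,D^kv=-(-1)^k\int v\,D^k(\phi l).
\]
When $k=1$, the integration by parts is valid because $l$ is left-continuous and $v$ is right-continuous. By Leibniz's rule,
\[
\int\phi\,(\tilde wv^2+\tilde c\,l)\,dt=\int\phi v\,dW-\int\phi v\tilde s\,dt-(-1)^k\sum_{j<k}\binom kj\int v\,\phi^{(k-j)}l^{(j)}\,dt .
\]
The left side is at least a constant times $\eta(x,R/2)$. The first term on the right is at most $\sup|W|\TV(\phi v)\lesssim\beta$. By \eqref{eq:interp}, the others are $\lesssim\eta^{1/2}(\eta^{1/2+\theta}+\beta)$. This proves \eqref{eq:decay}.

\medskip\emph{Step three: iterating.}
Let $R_i\equiv2^{-i}R_0$ and $0<r\le R_0$, and let $\eta_*>0$ satisfy $C_1\eta_*^\theta\le1/2$. Suppose that $\eta(x,R_0)\le\eta_*$, and that $\beta(x,R_i)\le\eta_*/(2C_1)$ whenever $R_i\ge r$. By \eqref{eq:decay} and induction, $\eta(x,R_i)\le\eta_*$ for all these $i$. Comparing $R$ with the next larger $R_i$, we get
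\begin{equation}\label{eq:iter}
\sup_{r\le R\le R_0}(\eta+\beta)(x,R)\le2^{2k+2}\eta_* .
\end{equation}
By step one, $\sup_{x\in J'}\eta(x,R_0)=o_P(1)$. So only $\beta$ needs attention.

The maximal inequality for VC classes \cite[Theorem~2.14.1]{vdVW} gives $\mathbb{E}\osc_IU_n\lesssim(|I|/n)^{1/2}$ for $I\subset J$. Therefore
\[
\mathbb{E}\sum_{i:R_i\ge T\delta_n}R_i^{-k-1}\osc_{[x_0-R_i,x_0+R_i]}U_n\lesssim T^{-k-1/2}.
\]
As $\zeta_n=o_P(\delta_n^k)$ and $\eta_*$ can be arbitrarily small, \eqref{eq:iter} implies that, for every $\eps>0$,
\begin{equation}\label{eq:tight}
\lim_{T\to\infty}\limsup_{n\to\infty}\mathbb{P}\Big(\sup_{T\delta_n\le R\le R_0}(\eta+\beta)(x_0,R)>\eps\Big)=0 .
\end{equation}
If an open subinterval of $(x_0-R,x_0+R)$ of length $R/m$ has no $\mu_n$-mass, then $\eta(x_0,R)\gtrsim m^{-2k-1}$ by Lemma~\ref{lem:elem}(d). So \eqref{eq:tight} proves (i).

By Bernstein's inequality and a union bound over a grid of mesh $1/n$, w.h.p.\ $\osc_IU_n\lesssim(|I|\log n/n)^{1/2}$ for all $I\subset J$ with $|I|\ge\log n/n$. Take $\eta_*\le2^{-2k-2}$ and $r=T\bar\delta_n$ with $T$ a large constant. Then w.h.p.\ \eqref{eq:iter} holds for all $x\in J'$ at once, and \eqref{eq:sup} with $R=r$ proves (iii).

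\medskip\emph{Step four: passing to the limit.}
Let $c_0\equiv c(x_0)$, let $w_0$ be the limit of $w_n(x_0)$, and let $b_n\equiv(p_0(x_0)/(nc_0^2))^\theta$. Define
\[
V_n(t)\equiv\frac{e_n(x_0+b_nt)}{c_0b_n^k},\quad L_n(t)\equiv\frac{\Lambda_n(x_0+b_nt)}{w_0c_0b_n^{2k}},\quad B_n(t)\equiv\frac{N_n(x_0+b_nt)-N_n(x_0)}{w_0c_0b_n^{k+1}} .
\]
Fix $T$. By \eqref{eq:sup} and \eqref{eq:tight}, the suprema of $|V_n^{(j)}|$ and $|L_n^{(j)}|$ over $[-T,T]$ are $O_P(1)$ for $j<k$, and so is $|D^kV_n|([-T,T])$. It follows that
\begin{equation}\label{eq:resc}
D^kV_n=\bar\mu_n-(1+o_P(1))\,dt,\qquad(-1)^kD^kL_n=(V_n+o_P(1))\,dt-dB_n ,
\end{equation}
uniformly on $[-T,T]$, where $\bar\mu_n\ge0$ and $\int L_n\,d\bar\mu_n=0$.

The same bounds show that the variation of $w_n$ over $[x_0-Tb_n,x_0+Tb_n]$ is $o_P(1)$. By integration by parts, $B_n$ is therefore uniformly within $o_P(1)$ of the local empirical process $\varsigma(U_n(x_0+b_nt)-U_n(x_0))/(c_0b_n^{k+1})$. By the choice of $b_n$, this process converges in law to a standard two-sided Brownian motion $B$.

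Take any subsequence. Apply the theorems of Prokhorov and Skorokhod to $B_n$ together with countably many real variables: the above $O_P(1)$ and $o_P(1)$ bounds for integer $T$, and $\eta(x_0,2^ib_n)$ for $i\ge1$ (set to zero if $2^ib_n>R_0$). Along a further subsequence we may assume that they all converge almost surely. The samples are carried to the new probability space through their conditional laws. By \eqref{eq:tight} and the portmanteau theorem, the limits $\eta_i$ of $\eta(x_0,2^ib_n)$ tend to zero almost surely as $i\to\infty$.

Fix a sample point. On each compact set, $V_n^{(k-1)}(t)+2t$ is eventually nondecreasing and bounded, and $(-1)^kL_n^{(k-1)}(t)+B_n(t-)$ is bounded and Lipschitz uniformly in $n$. By the theorems of Helly and Arzel\`a--Ascoli, every subsequence has a further one along which:
\begin{itemize}
\item $L_n$ converges locally uniformly to a continuous $L\ge0$;
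\item $V_n^{(j)}\to V^{(j)}$ locally uniformly for $j\le k-2$, and at continuity points for $j=k-1$;
\item $\bar\mu_n$ converges vaguely to $\mu=D^kV+dt$.
\end{itemize}
Then \eqref{eq:resc} and $\int L_n\,d\bar\mu_n=0$ pass to the limit, and $\eta_i\to0$ gives the growth condition. So $(V,L)$ solves \eqref{eq:limit}. By Lemma~\ref{lem:unique}, the convergence holds without this last extraction, and $(V,L)$ is measurable. Two copies of $(V,L)$ that are conditionally independent given $B$ must coincide. Hence $(V,L)$ is a measurable function of $B$, and its law does not depend on the subsequence.

The pair $(V(t_0+\cdot),L(t_0+\cdot))$ solves \eqref{eq:limit} for the Brownian motion $B(t_0+\cdot)-B(t_0)$. So $V$ is stationary. Since $\mu$ has countably many atoms, Fubini's theorem gives $\mu(\{0\})=0$ almost surely. Thus $V_n^{(j)}(0)\to V^{(j)}(0)$ for all $j<k$, which is (ii).

Finally, suppose that some $V^{(j)}(0)$ is almost surely constant. By stationarity $D^kV=0$, so $\mu=dt$ and $L=0$. Then $DB=V$, which is impossible for Brownian motion. \qed

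\subsection{Proof of Corollary~\ref{cor:local}}

We first record the likelihood inequality. Let $\hp$ be the NPMLE and $p$ a probability density with $P_n(p/\hp)\le1$. By \eqref{eq:kkt}, $p_0$ is such a density. Set $z\equiv(\hp-p)/(\hp+p)$. Since $(1-t)/(1+t)\ge(1-t)/2$ for $t\ge0$, we have $P_nz\ge0$. Also $\int pz=-\frac12\int(\hp-p)^2/(\hp+p)$. Therefore
\begin{equation}\label{eq:basic}
\frac12\int\frac{(\hp-p)^2}{\hp+p}\le(P_n-P_0)z-\int(p-p_0)z .
\end{equation}

\emph{Step one: consistency.}
In both models, $y\mapsto q_y(x)$ is continuous and vanishes at the ends of the index interval. So $F\mapsto p_F(x)$ is continuous on the vaguely compact set of sub-probability measures. The bounded class $\{(p_F-p_0)/(p_F+p_0)\}$ is then Glivenko--Cantelli, and \eqref{eq:basic} with $p=p_0$ gives $\int|\hp-p_0|\to0$ almost surely.

For the LSE, the moment condition and monotonicity give $p_0(x)\lesssim x^{-1/2}$, hence $p_0\in L^2$. Optimality over a convex set gives $\|\hp-p_0\|_2^2\le(P_n-P_0)(\hp-p_0)$. The nonnegative nonincreasing functions in the unit ball of $L^2(0,\infty)$ have the $P_0$-integrable envelope $x^{-1/2}$, so they form a Glivenko--Cantelli class. Thus $\|\hp-p_0\|_2^2\le o_P(1)(\|\hp\|_2+\|p_0\|_2)$, and the LSE is consistent in $L^2$.

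\medskip\emph{Step two: checking the assumptions.}
Take for $J$ a small interval around $x_0$. By \textbf{C0}, $p_0$ is Lipschitz and bounded away from zero on $J$.

In the $k$-monotone model, \textbf{A1} holds with $\mu_n=k!\,x^{-k}d\hF$ and $c_n=c=k!\,x^{-k}f_0$. Set
\[
\Lambda_n(y)\equiv\int_{(0,\infty)}\frac{(y-x)_+^{k-1}}{(k-1)!}\,d\rho_n(x).
\]
Then $D^k\Lambda_n=\rho_n$, which is \textbf{A3} with $s_n=0$. For the NPMLE, $\Lambda_n(y)=y^kS_n(y)/k!$ and \textbf{A2} follows from \eqref{eq:kkt}. For the LSE, \textbf{A2} follows by differentiating the criterion in the directions $q_y$ and $\pm\hp$.

In the exponential-sum model, let $\mathcal P(t)\equiv\prod_i(1+\lambda_it)$. Then $\mathcal P(D)g$ is the Dirac mass at zero. With $\Lambda_n\equiv|\lambda|S_n$,
\[
\mathcal P(D)(\hp-p_0)=d(\hF-F_0),\qquad\mathcal P(-D)\Lambda_n=|\lambda|\rho_n .
\]
The second identity gives \textbf{A3} with $\zeta_n=0$, and \eqref{eq:kkt} gives \textbf{A2}. The first identity gives \textbf{A1} with $\mu_n=d\hF/|\lambda|$ and $c=f_0/|\lambda|$, provided that $\sup_J|e_n^{(j)}|\to0$ for $j<k$. To check this, note that the characteristic function of $g$ has no zero, so $\hF\to F_0$ weakly by step one. Moreover, $e_n^{(j)}=\varsigma g^{(j)}*d(\hF-F_0)$, and $g^{(j)}$ is a bounded Lipschitz function plus a multiple of $1_{[0,\infty)}$. As $F_0$ is continuous near $x_0$, the convergence is uniform on $J$. Theorem~\ref{thm} now yields every claim except \eqref{eq:F}.

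\medskip\emph{Step three: the mixing distribution.}
Let $G_n(x)\equiv\int_{-\infty}^x(\hp-p_0)$. In the two models, respectively,
\[
(\hF-F_0)(x)=\sum_{j=0}^k\frac{(-x)^j}{j!}G_n^{(j)}(x)\qquad\text{and}\qquad\hF-F_0=\mathcal P(D)G_n .
\]
The first formula is linear in the mixing measure and is checked on Dirac masses by Taylor's formula. In both cases the term of highest order at $x_0$ is $|\lambda|e_n^{(k-1)}(x_0)$. By Theorem~\ref{thm}(ii), it remains to show that $G_n(x_0)=o_P(\delta_n)$.

Let $J'\subset J$ be a compact interval around $x_0$. Let $\chi$ be smooth, equal to one to the left of $J'$ and to zero to its right. Consider the NPMLE. Apply $(-x)^kD^k/k!$ or $\mathcal P(D)$ to $\chi\hp$, use Leibniz's rule, and invert. This gives
\[
\chi\hp=\int q_y\,\big(\chi(y)\,d\hF(y)+\xi_n(y)\,dy\big),
\]
where $\xi_n$ has support in $J'$ and $\sup|\xi_n|=O_P(1)$. Integrate against $\rho_n$. By \eqref{eq:kkt} and Theorem~\ref{thm}(iii),
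\[
\int\chi\hp-P_n\chi=\int S_n\xi_n=O_P(\bar\delta_n^{\,2k}).
\]
For the LSE the same difference equals $(-1)^k\int\Lambda_n\chi^{(k)}$ and obeys the same bound. Since $|G_n(x_0)-\int\chi(\hp-p_0)|\lesssim\sup_{J'}|e_n|$, we get $G_n(x_0)=O_P(n^{-1/2}+\bar\delta_n^{\,k})$. This is $o_P(\delta_n)$ because $k\ge2$. \qed

\subsection{Proof of Lemma~\ref{lem:weak}}

Write $e\equiv\hp-p_0$ and $E\equiv\hF-F_0$. By \textbf{C1}, $p_F=aF-\pi*F$ and $\int\pi=a$. In particular $p_0$ is continuous. The resolvent $u\equiv\sum_{i\ge1}(\pi/a)^{*i}$ is locally bounded, because its $i$th term is at most $C^ix^{i-1}/(i-1)!$ at $x\ge0$. Thus
\begin{equation}\label{eq:volt}
e=aE-\pi*E,\qquad aE=e+u*e .
\end{equation}

We use two facts on bracketing numbers $N_{[\,]}$. First, for a finite measure $Q$ on $\R$, the functions whose supremum norm and variation are at most $v$ satisfy
\begin{equation}\label{eq:bv}
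\log N_{[\,]}(\eps,L^2(Q))\lesssim v\,Q(\R)^{1/2}/\eps ;
\end{equation}
see \cite[Theorem~2.7.5]{vdVW}. Second, let $\mathcal Z$ be a class bounded by one, and set $\mathcal J(r)\equiv\int_0^r(1+\log N_{[\,]}(\eps,\mathcal Z,L^2(P_0)))^{1/2}d\eps$. By \cite[Lemma~3.4.2]{vdVW},
\begin{equation}\label{eq:max}
\mathbb{E}\sup_{z\in\mathcal Z,\,P_0z^2<r^2}|(P_n-P_0)z|\lesssim\frac{\mathcal J(r)}{\sqrt n}\Big(1+\frac{\mathcal J(r)}{r^2\sqrt n}\Big).
\end{equation}
Suppose that $\log N_{[\,]}(\eps,\mathcal Z,L^2(P_0))\le\kappa/\eps$ for all $\eps$, and that $n\ge\kappa^{-2}$. With $r_n\equiv(\kappa/n)^{1/3}$, the right side of \eqref{eq:max} is $\lesssim rr_n$ for $r\ge r_n$. Let $\nu\ge1$, and apply Markov's inequality on the shells of radii $2^i\nu r_n$. We find that, for an absolute constant $C$, with probability at least $1-C/\nu$,
\begin{equation}\label{eq:peel}
|(P_n-P_0)z|\le\tfrac18\big(P_0z^2+\nu^2r_n^2\big)\quad\text{for all }z\in\mathcal Z .
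\end{equation}

\emph{Step one: entropy and the global rate.}
Since $q_y(x)=0$ for $x<y$, \eqref{eq:kkt} gives
\[
\int(1+y)^\tau d\hF(y)=P_n\Big[\hp^{-1}\int(1+y)^\tau q_y\,d\hF(y)\Big]\le P_n(1+X)^\tau .
\]
Let $\mathcal F$ be the set of nonnegative measures $F$ on $[0,\infty)$ with $\int(1+y)^\tau dF\le2P_0(1+X)^\tau+2$. W.h.p.\ it contains $\hF+F_0$, with a margin of one in the defining inequality.

Let $F\in\mathcal F$. Then $Dp_F\ge-(\pi*dF)\,dx$, and $(\pi*dF)^2\le p_F\cdot((\pi^2/g)*dF)$ by the Cauchy--Schwarz inequality. Apply the chain rule to $\sqrt{p_F+t}$ and let $t\downarrow0$. The negative variation of $\sqrt{p_F}$ on $[x,\infty)$ is then at most
\[
\frac12\int_x^\infty\big((\pi^2/g)*dF\big)^{1/2}\lesssim(1+x)^{(1-\tau)/2},
\]
where we used the Cauchy--Schwarz inequality and \textbf{C2}. Since $p_F$ vanishes at infinity, the supremum and the total variation of $\sqrt{p_F}$ on $[x,\infty)$ obey the same bound.

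For a Borel set $A\subset[0,\infty)$ and $j\ge0$, define
\[
d_j\equiv2^{j(1-\tau)/2}\,\big|A\cap[2^j-1,2^{j+1}-1)\big|^{1/2},\qquad\mathcal H(A)\equiv\Big(\sum_jd_j^{2/3}\Big)^{3/2}.
\]
As $d_j\le2^{j(1-\tau/2)}$ and $\tau>2$, $\mathcal H(A)$ is finite. Apply \eqref{eq:bv} on the $j$th piece of $A$ with $\eps_j^2=\eps^2d_j^{2/3}/\sum_id_i^{2/3}$. One bracket suffices for all but finitely many $j$, and we obtain
\begin{equation}\label{eq:ent}
\log N_{[\,]}\big(\eps,\{\sqrt{p_F}:F\in\mathcal F\},L^2(A,dx)\big)\lesssim\mathcal H(A)/\eps .
\end{equation}

Now $z_n$ is an increasing Lipschitz function of $\sqrt{\hp/p_0}$. So w.h.p.\ it lies in a fixed class whose $L^2(P_0)$ bracketing entropy is $\lesssim1/\eps$. Moreover $P_0z_n^2\le\int e^2/(\hp+p_0)$. Inequalities \eqref{eq:basic} and \eqref{eq:peel} prove (i). Since $\hp+p_0\le2a$, \eqref{eq:volt} and the continuity of $F_0$ then give
\begin{equation}\label{eq:E}
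\|E\|_{L^2[0,T]}=O_P(n^{-1/3})\ \text{ for every }T,\qquad\|E\|_\infty+\|e\|_\infty=o_P(1).
\end{equation}

\medskip\emph{Step two: domination.}
Call $y_0$ \emph{regular} if $F_0(y_0-r)<F_0(y_0)<F_0(y_0+r)$ for all $r>0$. All but countably many support points of $F_0$ are regular, so $F_0$-almost every point is. We claim that a regular $y_0$ has a neighborhood $K$ and a constant $C_K$ such that, w.h.p.,
\begin{equation}\label{eq:dom}
g(x-y)+\pi(x-y)\le C_K\min(p_0,\hp)(x)\qquad\text{for all }x\in\R,\ y\in K .
\end{equation}
Indeed $p_0(y_0)>0$. By \eqref{eq:E}, both densities are w.h.p.\ bounded below on some $[y_0-r,y_0+r]$. Choose $r'\in(0,r/2)$ with $F_0(y_0+r)>F_0(y_0+2r')$, and let $|y-y_0|\le r'$. For $x<y_0-r$, the left side of \eqref{eq:dom} vanishes. For $x>y_0+r$, both densities are $\gtrsim g(x-y_0-2r')\ge g(x-y-r')$, and \textbf{C1} concludes.

Clearly \eqref{eq:dom} extends to finite unions $K$ of such neighborhoods. Taking $x=y$ shows that $p_0$ is bounded below on $K$. The functions $\psi_y\equiv\pi(\cdot-y)/p_0$, $y\in K$, are bounded by $C_K$. For every interval $I\subset K$,
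\begin{equation}\label{eq:psi}
P_0\sup_{y,y'\in I}(\psi_y-\psi_{y'})^2\le C_K\int\sup_{y,y'\in I}|\pi(x-y)-\pi(x-y')|\,dx\le C_K\TV(\pi)\,|I| .
\end{equation}

\medskip\emph{Step three: building the oracle.}
Let $\gamma,\ell>0$, to be chosen later. Take a finite union $K$ of compact intervals that satisfies \eqref{eq:dom} and has $F_0$-mass at least $1-\gamma$. Set $T\equiv\max K$ and $\mathcal E\equiv\|E\|_{L^2[0,T]}$. Partition $K$ into finitely many fixed intervals of length at most $\ell$. In each interval that contains at least two atoms of $\hF$, form the \emph{block} $[\sigma,\sigma')$ between the first atom and the last one.

Let $H$ equal $E$ minus its block average on each block, and zero elsewhere. Set
\[
F^*\equiv F_0+H,\quad h\equiv aH-\pi*H,\quad p^*\equiv p_0+h,\quad\tilde E\equiv E-H,\quad\tilde e\equiv\hp-p^*=a\tilde E-\pi*\tilde E .
\]
Both $H$ and $\tilde E$ have $L^2[0,T]$-norm at most $\mathcal E$.

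The signed measure $dF^*$ has total mass one, and $p^*=p_{F^*}$. It equals $d\hF$ inside the blocks and $dF_0$ outside their closures. It also has atoms of size at most $4\|E\|_\infty$ at the ends of the blocks. Write $F^+$ and $F^-$ for its positive and negative parts. By \eqref{eq:E}, both belong to $\mathcal F$ w.h.p. By \eqref{eq:E} and \eqref{eq:dom}, uniformly on $\R$,
\begin{equation}\label{eq:close}
|h|+p_{F^-}\le o_P(1)\,p_0 .
\end{equation}
So w.h.p.\ $p^*$ is a probability density and $p^*\ge p_0/2$.

The measure $F^-$ sits on selected indices, where $S_n$ vanishes. Hence $1-P_n(p^*/\hp)=\int S_n\,dF^*\ge0$, and \eqref{eq:basic} applies to $p^*$. With $z^*\equiv\tilde e/(\hp+p^*)$ and $\Xi^2\equiv\int\tilde e^2/(\hp+p^*)$, we obtain
\begin{equation}\label{eq:star}
\tfrac12\Xi^2\le(P_n-P_0)z^*-\int hz^*,\qquad P_0(z^*)^2\le2\Xi^2 .
\end{equation}

\medskip\emph{Step four: the empirical term in \eqref{eq:star}.}
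Let $\kappa>0$. We show that, for small $\gamma$ and any $\ell$, $z^*$ lies w.h.p.\ in a fixed class bounded by one with bracketing entropy at most $\kappa/\eps$. Let $\Gamma\subset\{p_0>0\}$ be a finite union of compact intervals, and set $A\equiv\{p_0>0\}\setminus\Gamma$. By dominated convergence, $\Gamma$ can be chosen to make $\mathcal H(A)$ as small as we wish.

On $A$, write
\[
z^*=\frac{t_1^2-t_2^2+t_3^2}{t_1^2+t_2^2-t_3^2},\qquad(t_1,t_2,t_3)\equiv\frac{(\sqrt{\hp},\sqrt{p_{F^+}},\sqrt{p_{F^-}})}{\sqrt{p_0}} .
\]
By \eqref{eq:close}, w.h.p.\ $t_2\in[3/4,2]$ and $t_3\in[0,1/2]$. On this range the map is monotone in each argument and Lipschitz with an absolute constant. By \eqref{eq:ent}, $z^*1_A$ lies in a class with entropy $\lesssim\mathcal H(A)/\eps$. The constant does not depend on $\Gamma$, $\gamma$, $K$ or $\ell$.

On $\Gamma$ we bound the variation. The function $\tilde E$ is constant on each block, and its jumps at the ends of the blocks are $o_P(1)$. The part of $K$ outside the closed blocks consists of a bounded number of intervals without atoms of $\hF$. Each has $F_0$-mass at most $2\|E\|_\infty$. Hence $\TV(\tilde E)\le2\gamma+o_P(1)$, and w.h.p.\ $\TV(\tilde e)\le5a\gamma$. Moreover $\|\tilde e\|_\infty=o_P(1)$, while $\hp+p^*=2\hp-\tilde e$ has bounded variation and is at least $p_0/2$. So w.h.p.\ the supremum and variation of $z^*1_\Gamma$ are at most $C_\Gamma\gamma$, where $C_\Gamma$ does not depend on $\gamma$, $K$ or $\ell$.

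In view of \eqref{eq:bv}, choosing first $\Gamma$ and then $\gamma$ gives the required class. Thus \eqref{eq:peel} applies to $z^*$ with $r_n=(\kappa/n)^{1/3}$.

\medskip\emph{Step five: the cross term in \eqref{eq:star}.}
By Fubini's theorem,
\[
\int hz^*=a\int Hz^*-\int H(y)\,P_0(\psi_yz^*)\,dy .
\]
Recall that $H$ integrates to zero on each block. By \eqref{eq:psi} and \eqref{eq:star}, the second term is at most a $K$-dependent constant times $\sqrt\ell\,\mathcal E\,\Xi$ in absolute value.

For the first term, let $x$ belong to a block $[\sigma,\sigma')$. Since $\tilde E$ is constant there,
\[
|\tilde e(x)-\tilde e(\sigma)|\le\|\pi(x-\cdot)-\pi(\sigma-\cdot)\|_2\,\mathcal E\lesssim\sqrt\ell\,\mathcal E .
\]
Also, $1/(\hp+p^*)(x)$ differs from $1/(2p_0(\sigma))$ by at most $o_P(1)$ plus the modulus of continuity of $1/p_0$ on $K$ at scale $\ell$. Subtract the constant $\tilde e(\sigma)/(2p_0(\sigma))$ from $z^*$ on each block, and use $\|\tilde e\|_{L^2[0,T]}\le2a\mathcal E$. Altogether,
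\begin{equation}\label{eq:cross}
\Big|\int hz^*\Big|\le\omega_n(\mathcal E^2+\mathcal E\,\Xi),\qquad\omega_n=\omega_K(\ell)+o_P(1),
\end{equation}
where $\omega_K(\ell)$ is deterministic and tends to zero with $\ell$.

\medskip\emph{Step six: conclusion.}
Combine \eqref{eq:peel}, \eqref{eq:star} and \eqref{eq:cross}. With probability at least $1-C/\nu-o(1)$ and with an absolute constant,
\[
\Xi\lesssim\nu\kappa^{1/3}n^{-1/3}+(\omega_n^{1/2}+\omega_n)\,\mathcal E .
\]
Let $\psi$ be smooth with compact support. Then $|\int\psi\tilde e|\le\sqrt2\,\|\psi\|_\infty\Xi$. Moreover,
\[
\Big|\int\psi h\Big|=\Big|\int H(y)\Big(a\psi(y)-\int\pi(t)\psi(y+t)\,dt\Big)dy\Big|\le2a\|\psi'\|_\infty\,\ell\sqrt T\,\mathcal E .
\]
Choose $\nu$ large, then $\kappa$ so that $\nu\kappa^{1/3}$ is small. This fixes $\Gamma$, $\gamma$, $K$ and $T$. By \eqref{eq:E}, $n^{1/3}\mathcal E$ is tight, and it does not depend on $\ell$. Finally, choose $\ell$ small. Since $e=\tilde e+h$, we conclude that $\int\psi e=o_P(n^{-1/3})$.

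Because $e=2p_0z_n+ez_n$, part (i) gives, for every bounded measurable $\psi$,
\begin{equation}\label{eq:ez}
\int\psi e=2P_0(\psi z_n)+O_P(n^{-2/3}).
\end{equation}
So $P_0(\psi z_n)=o_P(n^{-1/3})$ for $\psi$ in a dense subset of $L^2(P_0)$. As $n^{2/3}P_0z_n^2$ is tight, approximating $\Psi$ by finite nets proves (ii). \qed

\subsection{Proof of Corollary~\ref{cor:GW}}

We keep the notation of the previous proof and apply Theorem~\ref{thm} with $k=1$ and $\varsigma=1$. By \textbf{C0}, $x_0$ is regular. Choose $J$ so small that \eqref{eq:dom} holds on its closure and that $f_0$ is positive and continuous there. Then $p_0$ is Lipschitz and bounded away from zero on $J$.

By \eqref{eq:volt}, $De=a\,d\hF-(af_0+\pi*dE)\,dx$ on $J$, and $|\pi*dE|\le\TV(\pi)\|E\|_\infty$. So \eqref{eq:E} gives \textbf{A1} with $c=af_0$. The function $\Lambda_n\equiv S_n/a$ is left-continuous and satisfies \textbf{A2}. Differentiating in the index and using $P_0\psi_y=a$, we find
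\[
-D\Lambda_n=\rho_n+s_n\,dy,\qquad a\,s_n(y)=P_n\big(\pi(\cdot-y)/\hp\big)-P_0\psi_y .
\]

Now $p_0/\hp=1-2z_n+2z_n^2/(1+z_n)$. By \eqref{eq:dom},
\[
\frac{2\psi_y}{1+z_n}=\pi(\cdot-y)\Big(\frac1{p_0}+\frac1{\hp}\Big)\le2C_K .
\]
Hence, w.h.p.\ and for all $y\in J$,
\[
a|s_n(y)|\le\big|(P_n-P_0)\big(\psi_y(1-2z_n)\big)\big|+2|P_0(\psi_yz_n)|+2C_KP_nz_n^2 .
\]
By \eqref{eq:ent} and \eqref{eq:psi}, the functions $\psi_y(1-2z_n)$ and $z_n^2$ lie w.h.p.\ in fixed bounded classes with finite bracketing integrals. By \eqref{eq:max} and Lemma~\ref{lem:weak}(i), the first and third terms are $O_P(n^{-1/2})$ uniformly in $y$. By \eqref{eq:psi}, $\{\psi_y:y\in J\}$ is totally bounded in $L^2(P_0)$. By Lemma~\ref{lem:weak}(ii), the second term is uniformly $o_P(n^{-1/3})$. This proves \textbf{A3}, and Theorem~\ref{thm} yields
\[
n^{1/3}e(x_0)\rightsquigarrow\big(a\,p_0(x_0)f_0(x_0)\big)^{1/3}V(0).
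\]

The function $u(x_0-\cdot)1_{[0,x_0]}$ is bounded. So \eqref{eq:ez} and Lemma~\ref{lem:weak}(ii) give $(u*e)(x_0)=o_P(n^{-1/3})$. By \eqref{eq:volt}, $E(x_0)=e(x_0)/a+o_P(n^{-1/3})$.

It remains to identify $V(0)$. By \eqref{eq:limit}, the function $B(t)+t^2/2-L(t)$ has derivative $V(t)+t$, so it is a convex minorant of $B(t)+t^2/2$. It touches that path on the support of $\mu$ and is affine in between. This support is unbounded in both directions, by Lemma~\ref{lem:elem}(d) and the growth condition. The minorant is therefore the greatest one, and $V(0)$ is its slope at zero. This slope has the law of $\arg\min_t(B(t)+t^2/2)$ \cite{PR,GW}, which is that of $4^{1/3}\mathbb{C}$ by Brownian scaling. \qed

\end{document}
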